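\documentclass[11pt]{article}
\usepackage[letterpaper,textwidth=6.3in,textheight=9in,centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\setlist{nosep,leftmargin=2em}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\EB}{\E_{\cB}}
\newcommand{\PB}{\Pp_{\cB}}
\newcommand{\N}{\mathrm N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fm}{\mathfrak m}
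\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\An}[1]{\|#1\|_{\mathrm A}}
\newcommand{\rs}[2]{\Bigl(\frac{#1}{#2}\Bigr)}
\title{Non-vanishing of central \(L\)-values\\ for characters of any fixed order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\vspace{-3em}
\begin{abstract}
Let \(F\) be a number field, let \(r\ge3\), and let \(\chi\) run over the
Hecke characters of \(F\) of order \(r\) whose conductor has norm at most
\(X\). We prove that \(L(1/2,\chi)\ne0\) for a positive proportion of them.
The field need not contain the \(r\)th roots of unity. In particular, the
result holds for Dirichlet characters of every order. More precisely, with
\(Q=\log\log X\), the value \(\log|L(1/2,\chi)|\) is within a bounded
distance of any prescribed \(v=O(Q)\) for a proportion
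\(\gg Q^{-1/2}\exp(-v^2/Q)\) of the characters. We quote the Riemann
hypothesis for Dedekind zeta functions from preprints of December 2026.
The main step is a twisted first moment over conductors with two large
prime factors, where the power reciprocity law produces cancellation
among the root numbers.
\end{abstract}

\section{Results, arithmetic input, and plan of the proof}\label{sec:results}

Fix a number field \(F\subset\mathbb C\) and an integer \(r\ge3\). Hecke
characters are primitive and of finite order, and we regard them as
functions on ideals. Let \(\ff(\chi)\) be the finite part of the conductor
of \(\chi\), and let \(q(\chi)=\N\ff(\chi)\) be its absolute norm. Put
\[
 \cF(X)=\{\chi:\ \chi\text{ has order exactly }r,\ q(\chi)\le X\},
 \qquad Q=\log\log X,
\]
and let \(\Pp_X\) and \(\E_X\) refer to the uniform measure on \(\cF(X)\).
Implied constants may depend on \(F\) and \(r\).

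We rely on one theorem about zeros, which we call (ERH): \emph{every zero
of a Dedekind zeta function in the strip \(0<\Rea s<1\) has real part
\(1/2\).} It is the main result of the preprint \cite{ERH}, and
Liu~\cite{Liu} gives two further derivations. Even for \(F=\QQ\) we need
more than the earlier theorem for Dirichlet \(L\)-functions described
in~\cite{Banks}. These proofs are recent, and we quote (ERH) without
checking them. A reader may instead take it as a hypothesis in all that
follows. The results are also new in that form.

\begin{theorem}[Non-vanishing for every order]\label{thm:main}
There is \(c>0\), depending only on \(F\) and \(r\), such that
\[
 \Pp_X\{L(\tfrac12,\chi)\ne0\}\ge c
\]
for all sufficiently large \(X\).
\end{theorem}

We record the cases \(F=\QQ\) and \(r=3\) separately. Write \(d(r)\) for
the number of divisors of \(r\).

\begin{corollary}[Dirichlet characters and cubic extensions]\label{cor:Q}
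\leavevmode
\begin{enumerate}
\item[\textup{(a)}] For every \(r\ge3\), a positive proportion of the
primitive Dirichlet characters of order \(r\) and conductor at most \(X\)
have \(L(\frac12,\chi)\ne0\). Their number is
\(\asymp X(\log X)^{d(r)-2}\).
\item[\textup{(b)}] For every \(F\), the function \(\zeta_E/\zeta_F\) is
nonzero at \(1/2\) for a positive proportion of the cyclic cubic
extensions \(E/F\), ordered by the norm of the conductor.
\end{enumerate}
\end{corollary}

\begin{proof}
For \(F=\QQ\) we have \(|\cF(X)|\asymp X(\log X)^{d(r)-2}\); see
Section~\ref{sec:all}. In (b), each extension corresponds to one pair
\(\chi,\bar\chi\), and the value in question is \(|L(\frac12,\chi)|^2\).
\end{proof}

Over \(\QQ\), a positive proportion was known for quadratic characters
\cite{Sound00} and, under GRH, for families of cubic and quartic
characters \cite{GZ21}. We know of no such result, conditional or not,
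for any \(r\ge5\). For general \(r\) it was known for squarefree families
over fields containing the \(2r\)th roots of unity \cite{DIPP}.
Section~\ref{sec:related} gives the details. We obtain
Theorem~\ref{thm:main} from a statement that also locates the nonzero
values. Set \(\log0=-\infty\).

\begin{theorem}[Fixed-width windows for central values]\label{thm:window}
Fix \(\kappa\ge1\). There are \(h,c,X_0>0\), depending only on
\(F,r,\kappa\), such that for \(X\ge X_0\) and every real \(v\) with
\(|v|\le\kappa Q\),
\begin{equation}\label{eq:window}
 \Pp_X\bigl\{\,\bigl|\log|L(\tfrac12,\chi)|-v\bigr|\le h\bigr\}
 \ge c\,Q^{-1/2}e^{-v^2/Q}.
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take \(\kappa=1\), and sum \eqref{eq:window} over the multiples \(v\) of
\(2h+1\) in \([-\sqrt Q,\sqrt Q]\). The events are disjoint, and
\(L(\frac12,\chi)\ne0\) on each of them.
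\end{proof}

The right side of \eqref{eq:window} has the order of the density of a
centered Gaussian of variance \(Q/2\). This is the limiting law suggested
by the unitary model of Keating and Snaith~\cite{KS}.

\begin{corollary}[Distribution, tails and moments]\label{cor:dist}
Write \(L=L(\frac12,\chi)\).
\begin{enumerate}
\item[\textup{(a)}] There is \(c=c(F,r)>0\) such that, for all real
\(a<b\),
\[
 \liminf_{X\to\infty}\Pp_X\Bigl\{a<\frac{\log|L|}{\sqrt{Q/2}}<b\Bigr\}
 \ge c\int_a^be^{-x^2/2}\,dx.
\]
\item[\textup{(b)}] For large \(X\) and \(0\le V\le\kappa Q\), each of the
events \(|L|>e^V\) and \(0<|L|<e^{-V}\) has probability
\(\gg_\kappa\sqrt Q\,(V+\sqrt Q)^{-1}e^{-V^2/Q}\).
\item[\textup{(c)}] For each real \(k\) and large \(X\),
\(\E_X[|L|^{2k}\mathbf 1_{\{L\ne0\}}]\gg_k(\log X)^{k^2}\).
\end{enumerate}
\end{corollary}

The deduction is at the end of Section~\ref{sec:all}. All of these
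statements are lower bounds. We do not compute \(c\) or \(h\), and the
method gives a small \(c\) and a large \(h\).

\subsection{The twisted first moment}\label{sec:families}

Fix a finite set \(S\) of prime ideals of \(F\), containing the divisors
of \(r\), such that the ring \(\cO_S\) of \(S\)-integers is principal. For
each nonzero ideal \(\fa\) of \(\cO_F\) choose a generator \(\alpha_\fa\)
of \(\fa\cO_S\). Let \(\mu_r\subset\mathbb C\) be the group of \(r\)th
roots of unity, and put
\[
 K=F\bigl(\mu_r,\ u^{1/r}:u\in\cO_S^\times\bigr).
\]
This is a totally complex finite Galois extension of \(F\), unramified at
the prime ideals outside \(S\). Let \(\cP(P)\) be the set of primes
\(\fP\) of \(K\) that have degree one over \(F\), do not lie above \(S\),
and satisfy \(P<\N\fP\le2P\). The prime ideal theorem gives
\(|\cP(P)|\sim P/\log P\). For such a prime, \(\fp=\fP\cap F\) splits
completely in \(K\), and we define
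\[
 \psi_\fP(\fa)=\rs{\alpha_\fa}{\fP}
\]
by the \(r\)th power residue symbol, with value zero if \(\fp\mid\fa\).
The choice of \(\alpha_\fa\) does not matter, because \(S\)-units are
\(r\)th powers in \(K\). Since \(\cO_F/\fp=\cO_K/\fP\), the function
\(\psi_\fP\) is a Hecke character of \(F\) of order \(r\) and conductor
\(\fp\). It is unramified at infinity and equals \(1\) at the primes of
\(S\). For \(F=\QQ\) it is an even Dirichlet character of order \(r\) to a
prime modulus.

Let \(\chi_0\) be any Hecke character of \(F\), with conductor \(\ff_0\)
of norm \(q_0\), and suppose that
\begin{equation}\label{eq:sizes}
 q_0\le X^{1/20},\qquad X^{1/4}\le P_1\le X^{1/3},\qquad
 P_2=\frac X{4q_0P_1}.
\end{equation}
The associated \emph{two-prime family} is
\(\cB=\cP(P_1)\times\cP(P_2)\), with uniform measure \(\PB\) and mean
\(\EB\). To \((\fP_1,\fP_2)\in\cB\) we attach
\[
 \psi_i=\psi_{\fP_i},\qquad\psi=\psi_1\psi_2,\qquad\chi=\chi_0\psi .
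\]
For large \(X\) we have \(P_2\ge X^{3/5}\),
\(\ff(\chi)=\ff_0\fp_1\fp_2\) and \(q(\chi)\le X\).

The model for \(\psi(\fp)\) is a family of independent variables
\(U_\fp\), uniform on \(\mu_r\) for \(\fp\notin S\) and equal to \(1\) for
\(\fp\in S\). Its law and mean are denoted by \(\Pp\) and \(\E\). Extend
\(U\) to ideals by complete multiplicativity. Any function \(f\) of
\((U_\fp)_{\N\fp\le y}\) has a unique expansion
\(f=\sum_\fm f_\fm U(\fm)\) over the divisors \(\fm\) of
\(\prod_{\N\fp\le y,\,\fp\notin S}\fp^{r-1}\). Put
\(\An f=\sum_\fm|f_\fm|\). This norm is submultiplicative and invariant
under complex conjugation. Substituting \(\psi(\fp)\) for \(U_\fp\) turns
\(f\) into a function on \(\cB\), for which we use the same letter.

\begin{theorem}[Twisted first moment]\label{thm:first}
Assume \eqref{eq:sizes}, let \(X\) be large, and let
\(\max_{\fp\in S}\N\fp\le y\le X^{1/1000}\). For every function \(f\) of
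\((U_\fp)_{\N\fp\le y}\),
\begin{equation}\label{eq:zeroth}
 \EB f=\E f+O(X^{-1/50}\An f)
\end{equation}
and
\begin{equation}
 \boxed{\displaystyle
 \EB\bigl[L(\tfrac12,\chi)f\bigr]
 =C_y\,\E\Bigl[f\prod_{\N\fp\le y}
 \Bigl(1-\frac{\chi_0(\fp)U_\fp}{\sqrt{\N\fp}}\Bigr)^{-1}\Bigr]
 +O(X^{-1/50}\An f),}
 \tag{FM}\label{eq:FM}
\end{equation}
where
\(C_y=\prod_{\N\fp>y}(1-\chi_0(\fp)^r\N\fp^{-r/2})^{-1}=1+O(y^{-1/2})\).
The implied constants are independent of \(\chi_0,P_1,y\) and \(f\).
\end{theorem}

\subsection{Plan of the proof}

Under (ERH), the mean of \(\psi(\fa)\) over \(\cB\) has square-root
cancellation in each of the two primes. This evaluates the first sum of an
approximate functional equation even when its length is \(X^{9/10}\). The
dual sum is then short, and a small power saving in the mean of the root
number disposes of it. The root number is a function of \(\fP_1\), times a
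function of \(\fP_2\), times \(\psi_1(\fp_2)\psi_2(\fp_1)\). By power
reciprocity the last factor oscillates as soon as \(r\ge3\).
Cauchy--Schwarz removes the other two factors, so nothing about the
individual Gauss sums is needed. Sections~\ref{sec:bilinear}
and~\ref{sec:first} prove Theorem~\ref{thm:first} in this way.

Sections~\ref{sec:parameters}--\ref{sec:windows} prove \eqref{eq:window}
inside a two-prime family. We weight the family by a square that
concentrates the logarithm of a short Euler product near \(v\). For this
weight, \eqref{eq:FM} bounds a mollified first moment from below, while
\eqref{eq:zeroth} and an upper bound for \(\log|L|\) control the mollified
second moment. Section~\ref{sec:all} shows that the two-prime families
fill a positive proportion of \(\cF(X)\).

Throughout we use \(\#\{\fp:\N\fp\le x\}\ll x/\log x\) and
\begin{equation}\label{eq:mertens}
 \sum_{\N\fp\le x}\frac1{\N\fp}=\log\log x+O(1),\qquad
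 \sum_{\N\fp\le x}\frac{\log\N\fp}{\N\fp}\ll\log x .
\end{equation}

\section{Relation to earlier results}\label{sec:related}

A conjecture that goes back to Chowla predicts \(L(\frac12,\chi)\ne0\) for
every Dirichlet character. Among the \(\asymp X^2\) primitive characters
of conductor at most \(X\), only \(X^{1+o(1)}\) have a given order, so
theorems about all characters say nothing about them. Where a result below
was proved under GRH for Hecke \(L\)-functions of finite order, that
assumption is contained in (ERH).

\paragraph{Dirichlet characters.}
Soundararajan~\cite{Sound00} proved non-vanishing for at least \(7/8\) of
the quadratic characters \(\chi_{8d}\) with \(d>0\) odd and squarefree.
Baier and Young~\cite{BY} evaluated the first moment for cubic characters,
and Gao and Zhao~\cite{GZ23} treat first moments for the orders \(3\),
\(4\) and \(6\). Under GRH, Gao and Zhao~\cite{GZ21} obtain a positive
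proportion for cubic characters of conductor prime to \(3\), and for
quartic characters of odd conductor whose square is primitive. These first
moments pass from Gauss sums over \(\QQ\) to Gauss sums over the imaginary
quadratic field \(\QQ(\mu_r)\), where the theory of metaplectic forms
applies. That passage uses \(\varphi(r)=2\). Theorem~\ref{thm:first} has
no such restriction, but it concerns a subfamily and does not evaluate the
first moment over all of \(\cF(X)\). Remark~\ref{rem:thin} covers the
analogue, for every order, of the quartic family in~\cite{GZ21}.

\paragraph{Fields containing the roots of unity.}
For \(\mu_r\subset F\), first moments and quantitative non-vanishing were
studied by Friedberg, Hoffstein and Lieman~\cite{FHL} and by Blomer,
Goldmakher and Louvel~\cite{BGL}. David and G\"ulo\u{g}lu~\cite{DG}
obtained the proportion \(2/13\) in a cubic family over \(\QQ(\mu_3)\)
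under GRH. Positive proportions that use no information on zeros were
proved by David, de Faveri, Dunn and Stucky~\cite{DdFDS} for cubic
characters over \(\QQ(\mu_3)\), and by Castillo, de Faveri and
Dunn~\cite{CdFD} for quartic characters over \(\QQ(i)\). The closest
result to Theorem~\ref{thm:main} is that of Diaconu, Ion, Pa\c{s}ol and
Popa~\cite[Theorem~C]{DIPP}, for every \(r\ge3\) and every
\(F\supset\mu_{2r}\). For those fields their result has the advantages of
an explicit proportion and of independence from (ERH).
Theorem~\ref{thm:main} removes the condition on \(F\). For function fields
see David, Florea and Lal\'in~\cite{DFL21,DFL25}.

\paragraph{The size of the central values.}
Radziwi\l\l{} and Soundararajan~\cite{RS24} prove lower bounds of the form
in Corollary~\ref{cor:dist}(a) under GRH, in families where the one-level
density gives a positive proportion of non-vanishing.
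McGoldrick~\cite{McG} studies the distribution of central values for Hecke
characters of fixed order. For \(\log|\zeta(\frac12+it)|\), Arguin and
Creighton~\cite{AC} obtain Gaussian lower bounds for the upper tail at
deviations of order \(\log\log T\). Theorem~\ref{thm:window} treats
windows of bounded width at deviations of either sign.

\paragraph{Techniques.}
Unbalanced approximate functional equations are standard in this subject;
see~\cite{BY}. Heath-Brown and Patterson~\cite{HBP} used twisted
multiplicativity to estimate bilinear forms in cubic Gauss sums.
Radziwi\l\l{} and Yang~\cite{RY} prove non-vanishing of twists by
restricting to moduli with a prescribed factorization. The upper bound for
\(\log|L|\) is due to Soundararajan~\cite{Sound09}, in the general form of
Chandee~\cite{Chandee}, and the decomposition according to the first large
block of primes is Harper's~\cite{Harper}. Mollifiers made of truncated
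exponentials come from Radziwi\l\l{} and Soundararajan~\cite{RS15}. They
were combined with Harper's method by Lester and Radziwi\l\l~\cite{LR} and
in~\cite{DFL21}. The window polynomial \eqref{eq:polynomials}, a Fourier
integral of such exponentials, is a smoothed form of the one constructed
by Hughes~\cite{Hughes} for the argument of a Dirichlet \(L\)-function. As
in that paper, we estimate high moments of a single correction polynomial
against its square.

\section{One prime sum and one bilinear form}\label{sec:bilinear}

\begin{lemma}[Character sums over primes]\label{lem:primes}
Let \(\fn\) be a nonzero ideal of \(\cO_F\). Let \(\Theta\ne1\) be a Hecke
character of \(K\) with \(\Theta^r=1\), ramified only above \(S\) and the
divisors of \(\fn\). For large \(P\),
\[
 \frac1{|\cP(P)|}\sum_{\fP\in\cP(P),\ \fP\nmid\fn}\Theta(\fP)
 \ll P^{-1/2}\log^2(P\N\fn).
\]
\end{lemma}

\begin{proof}
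Let \(E/K\) be the cyclic extension cut out by \(\Theta\). Its degree over
\(\QQ\) is bounded, hence so is the exponent of each prime in its
discriminant \(d_E\). Thus \(\log|d_E|\ll\log(2\N\fn)\). Under (ERH), the
Chebotarev theorem \cite[Th\'eor\`eme~4]{Serre} says that each element of
\(\operatorname{Gal}(E/K)\) is the Frobenius of
\[
 \frac{\operatorname{Li}(x)}{[E:K]}
 +O\bigl(x^{1/2}(\log|d_E|+[E:\QQ]\log x)\bigr)
\]
primes of norm at most \(x\). The main terms cancel when summed against
\(\Theta\). The omitted primes of norm at most \(2P\) have degree above
one, lie above \(S\), or divide \(\fn\). They number
\(O(P^{1/2}+\log\N\fn)\).
\end{proof}

Put \(\delta(\fa)=\E U(\fa)\). This is \(1\) if every prime outside \(S\)
occurs in \(\fa\) to a power divisible by \(r\), and \(0\) otherwise. If
\(\delta(\fa)=1\), then \(\alpha_\fa\) is an \(S\)-unit times an \(r\)th
power. Hence \(\psi_\fP(\fa)=1\), except for the \(O(\log\N\fa/\log P)\)
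primes of \(\cP(P)\) that divide \(\fa\). If \(\delta(\fa)=0\), then
\(\alpha_\fa\) is not an \(r\)th power in \(K\), because \(K/F\) is
unramified outside \(S\). In that case \(\fP\mapsto\psi_\fP(\fa)\) comes
from a nontrivial character of \(K(\alpha_\fa^{1/r})/K\), and
Lemma~\ref{lem:primes} applies to both coordinates of \(\cB\). Since
\(P_1P_2\gg X^{19/20}\), we obtain
\begin{equation}\label{eq:orth}
 \EB\psi(\fa)=
 \begin{cases}
  1+O(X^{-1/4}\log\N\fa)&\text{if }\delta(\fa)=1,\\
  O\bigl(X^{-19/40}\log^4(X\N\fa)\bigr)&\text{if }\delta(\fa)=0.
 \end{cases}
\end{equation}

Let \(W(\chi)\) be the root number of \(\chi\), so that \(|W(\chi)|=1\).
We use two classical identities. First, if \(\chi'\) and \(\chi''\) have
coprime conductors and \(\chi''\) is unramified at infinity, then
\begin{equation}\label{eq:twisted}
 W(\chi'\chi'')=W(\chi')W(\chi'')\,\chi'(\ff(\chi''))\,\chi''(\ff(\chi')).
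\end{equation}
This is the product over all places of the rule for an unramified twist of
a local constant \cite[\S3.2]{Tate}. Over \(\QQ\) it is the Chinese
remainder theorem for Gauss sums. Second, let \(a,b\in K^\times\) have no
prime in common outside the set \(S_K\) of primes above \(S\). If \(b\) is
a local \(r\)th power at every prime of \(S_K\), then
\begin{equation}\label{eq:reciprocity}
 \prod_{\fP\notin S_K}\rs a\fP^{\operatorname{ord}_\fP b}
 =\prod_{\fP\notin S_K}\rs b\fP^{\operatorname{ord}_\fP a},
\end{equation}
where factors with exponent zero are omitted. This is the power
reciprocity law \cite[Exercise~2]{CF}; the Hilbert symbols at \(S_K\) and
at the complex places are trivial.

\begin{proposition}[Cancellation of root numbers]\label{prop:root}
For all functions \(a\) on \(\cP(P_1)\) and \(b\) on \(\cP(P_2)\) of
modulus at most one,
\[
 \EB\bigl[a(\fP_1)b(\fP_2)W(\chi)\bigr]\ll X^{-1/8}\log X .
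\]
\end{proposition}

\begin{proof}
Two applications of \eqref{eq:twisted} give
\[
 W(\chi)=W(\chi_0)\,\psi_1(\fp_2)\psi_2(\fp_1)
 \prod_{i=1,2}W(\psi_i)\chi_0(\fp_i)\psi_i(\ff_0).
\]
Absorb every factor except \(\psi_1(\fp_2)\psi_2(\fp_1)\) into \(a\) and
\(b\), and apply Cauchy--Schwarz in \(\fP_2\). The squared modulus of the
mean is at most
\begin{equation}\label{eq:CS}
 \frac1{|\cP(P_1)|^2}\sum_{\fP_1,\fP_1'\in\cP(P_1)}
 \Bigl|\frac1{|\cP(P_2)|}\sum_{\fP_2\in\cP(P_2)}\Theta(\fP_2)\Bigr|.
\end{equation}
Here, with \(\psi_1'=\psi_{\fP_1'}\), \(\pi=\alpha_{\fp_1}\) and
\(\pi'=\alpha_{\fp_1'}\),
\[
 \Theta(\mathfrak A)=
 \psi_1(\N_{K/F}\mathfrak A)\,\overline{\psi_1'(\N_{K/F}\mathfrak A)}\,
 \rs\pi{\mathfrak A}\overline{\rs{\pi'}{\mathfrak A}}
\]
for ideals \(\mathfrak A\) of \(K\) prime to \(S\) and to
\(\fp_1\fp_1'\). This formula defines a Hecke character of \(K\) with
\(\Theta^r=1\), ramified only above \(S\), \(\fp_1\) and \(\fp_1'\).

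We claim that \(\Theta\ne1\) when \(\fp_1\ne\fp_1'\). By the Chinese
remainder theorem choose \(\gamma\in\cO_K\) that generates
\((\cO_K/\fP_1)^\times\), is \(1\) modulo every other prime above
\(\fp_1\fp_1'\), and is so close to \(1\) at each prime of \(S_K\) that it
is a local \(r\)th power there. Then \(\zeta=(\gamma/\fP_1)\) is a
primitive \(r\)th root of unity. Since \(\fp_1\) splits completely,
\(\sigma\gamma\equiv1\pmod{\fP_1}\) for every \(\sigma\ne1\) in
\(\operatorname{Gal}(K/F)\). Therefore
\(\N_{K/F}\gamma\equiv\gamma\pmod{\fP_1}\), and likewise
\(\N_{K/F}\gamma\equiv1\pmod{\fP_1'}\). At \(\mathfrak A=(\gamma)\) the
first two factors of \(\Theta\) are thus \(\zeta\) and \(1\). By
\eqref{eq:reciprocity},
\[
 \rs\pi{(\gamma)}=\prod_{\fP\mid\fp_1}\rs\gamma\fP=\zeta,\qquad
 \rs{\pi'}{(\gamma)}=\prod_{\fP\mid\fp_1'}\rs\gamma\fP=1 .
\]
Hence \(\Theta((\gamma))=\zeta^2\), which is not \(1\) because \(r\ge3\).

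By Lemma~\ref{lem:primes}, the pairs with \(\fp_1\ne\fp_1'\) contribute
\(O(P_2^{-1/2}\log^2X)\) to \eqref{eq:CS}. The other pairs contribute
\(O(P_1^{-1}\log X)\). Both terms are \(O(X^{-1/4}\log^2X)\).
\end{proof}

\section{Evaluation of the twisted first moment}\label{sec:first}

\begin{proof}[Proof of Theorem~\ref{thm:first}]
By linearity we may take \(f=U(\fm)\), where
\(\log\N\fm\ll y\le X^{1/1000}\). Then \eqref{eq:zeroth} follows at once
from \eqref{eq:orth}.

Put \(T=X^{9/10}\). Since \(L(s,\chi)\) is entire, Mellin inversion and a
shift past \(s=0\) give
\begin{equation}\label{eq:afe}
 L(\tfrac12,\chi)=\sum_\fa\frac{\chi(\fa)}{\sqrt{\N\fa}}e^{-\N\fa/T}
 -\frac1{2\pi i}\int_{(-3/4)}L(\tfrac12+s,\chi)\Gamma(s)T^s\,ds .
\end{equation}
We multiply by \(\psi(\fm)\) and average over \(\cB\).

\emph{The integral.} On \(\Rea s=-3/4\) the functional equation reads
\[
 L(\tfrac12+s,\chi)=W(\chi)\,q(\chi)^{-s}\gamma_0(s)
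 \sum_\fa\frac{\bar\chi(\fa)}{\N\fa^{1/2-s}},
\]
and the series converges absolutely. The factor \(\gamma_0(s)\) depends
only on \(F\) and the infinite part of \(\chi_0\), and has polynomial
growth on this line. For fixed \(\fa\) and \(s\), the quantity
\(X^{-3/4}q(\chi)^{-s}\bar\chi(\fa)\psi(\fm)\) has the form
\(a(\fP_1)b(\fP_2)\) with \(|a|,|b|\le1\). By
Proposition~\ref{prop:root} and the decay of \(\Gamma(s)\), the integral
contributes
\[
 \ll(X/T)^{3/4}X^{-1/8}\log X=X^{-1/20}\log X .
\]

\emph{The sum.} By \eqref{eq:orth}, the terms with \(\delta(\fa\fm)=0\)
contribute
\[
 \ll X^{-19/40}T^{1/2}(y+\log X)^4\ll X^{-1/40+4/1000}\le X^{-1/50}.
\]
For the remaining terms we have, uniformly in \(\fm\),
\[
 \sum_\fa\frac{\delta(\fa\fm)}{\N\fa^{5/12}}
 \le\zeta_F(5r/12)\prod_{\fp\in S}(1-\N\fp^{-5/12})^{-1}\ll1,
\]
because \(5r/12>1\). So replacing \(\EB\psi(\fa\fm)\) by \(1\) costs
\(O(X^{-1/4}y)\). Since \(1-e^{-x}\le x^{1/12}\), removing the exponential
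costs \(O(T^{-1/12})\). We are left with the absolutely convergent series
\[
 \sum_\fa\frac{\chi_0(\fa)\delta(\fa\fm)}{\sqrt{\N\fa}}
 =\prod_\fp\E\Bigl[U_\fp^{\operatorname{ord}_\fp\fm}
 \Bigl(1-\frac{\chi_0(\fp)U_\fp}{\sqrt{\N\fp}}\Bigr)^{-1}\Bigr].
\]
The primes of norm above \(y\) give \(C_y\), and the others give the
expectation in \eqref{eq:FM}.
\end{proof}

\section{Parameters, the mollifier and the window polynomial}
\label{sec:parameters}

Through Section~\ref{sec:windows}, fix \(\kappa\ge1\) and \(B>0\), and
consider a two-prime family with
\begin{equation}\label{eq:B}
 \sum_{\fp\mid\ff_0}\frac1{\N\fp}\le B .
\end{equation}
Let \(|v|\le\kappa Q\), and put \(\lambda=2v/Q\), \(R=\kappa+2\) and
\(L=L(\frac12,\chi)\). In the model, \(\chi(\fp)\) stands for
\(\chi_0(\fp)U_\fp\). We shall choose a large constant \(y_*\), then a
small constant \(\beta\), and finally take \(X\) large. Implied constants
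may depend on \(\kappa,B,y_*\), but on \(\beta\) only where indicated.
All estimates are uniform in \(v,\chi_0,P_1\).

\subsection{Blocks of primes and the upper bound}

For \(1\le j\le J\) let
\[
 \beta_j=\beta e^{j-J},\qquad y_j=X^{\beta_j},
\]
where \(J\) is the largest integer for which \(y_1\ge y_*\). Thus
\(y_1<y_*^e\) and \(J\ll Q\). Block \(1\) consists of the primes of norm at
most \(y_1\), and block \(j\ge2\) of those with \(y_{j-1}<\N\fp\le y_j\).
On every block \(\sum1/\N\fp\ll1\). Define
\[
 \Lambda_j=-\sum_{\fp\text{ in block }j}
 \log\Bigl(1-\frac{\chi(\fp)}{\sqrt{\N\fp}}\Bigr),\qquad
 Y_j=\Rea\Lambda_j,\qquad\Lambda=\sum_j\Lambda_j,\qquad Y=\Rea\Lambda .
\]
We write \(Y_{\le j}\) and \(Y_{>j}\) for the partial sums. With
\[
 w_j(n)=n^{-1/\log y_j}\Bigl(1-\frac{\log n}{\log y_j}\Bigr)_+,
 \qquad 0\le1-w_j(n)\le\min\Bigl(1,\frac{2\log n}{\log y_j}\Bigr),
\]
the correction polynomial at level \(j\) is
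\[
 D_j=\Rea\sum_{\N\fp\le y_j}\frac{\chi(\fp)}{\sqrt{\N\fp}}
 \bigl(w_j(\N\fp)-1\bigr).
\]

\begin{lemma}[Upper bound at each level]\label{lem:upper}
There is \(C_0\), depending only on \(F\), such that if \(y_*\ge e^2\) and
\(\beta\le1\), then everywhere on \(\cB\)
\[
 \log|L|\le Y_{\le j}+D_j+C_0/\beta_j\qquad(1\le j\le J).
\]
\end{lemma}

\begin{proof}
The zeros of \(L(s,\chi)\) in the critical strip are zeros of the zeta
function of the class field of \(\chi\), so (ERH) puts them on the line.
Chandee's bound \cite[Theorem~2.1]{Chandee}, with length \(y_j\) and shift
\(1/\log y_j\), then states that
\[
 \log|L|\le\Rea\sum_{\N\fp\le y_j}\sum_{k\ge1}
 \frac{\chi(\fp)^k}{k\,\N\fp^{k/2}}\,w_j(\N\fp^k)
 +\frac{\log q(\chi)}{\log y_j}+O_F(1).
\]
Subtract \(Y_{\le j}\) from the double sum. The terms with \(k=1\) give
\(D_j\). Those with \(k\ge2\) give
\(O(\sum_{\N\fp\le y_j}\log\N\fp/(\N\fp\log y_j))=O_F(1)\).
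\end{proof}

\subsection{The two polynomials}

Put
\[
 c_j=\beta_j^{-2/3},\qquad n_j=\lceil\beta_j^{-3/4}\rceil,\qquad
 m_j=\Bigl\lfloor\frac1{1000\beta_j}\Bigr\rfloor,\qquad
 b_j=\Bigl|\frac{\Lambda_j}{c_j}\Bigr|^{2m_j}
    +\Bigl|\frac{D_j}{c_j}\Bigr|^{2m_j}.
\]
Let \(e_n(z)=\sum_{k\le n}z^k/k!\), and fix a smooth probability density
\(\phi\) on \(\mathbb R\) supported in \([-1,1]\). The mollifier and the
window polynomial are
\begin{equation}\label{eq:polynomials}
 M=\prod_{j\le J}e_{n_j}(-\Lambda_j),\qquad
 \Phi=\int\phi(\xi)e^{-i\xi v}
 \prod_{j\le J}e_{n_j}\bigl((\lambda/2+i\xi)Y_j\bigr)\,d\xi .
\end{equation}
Let \(M_{>j}\) be the product of the factors of \(M\) with index above
\(j\). The norms \(\An{\Lambda_j}\), \(\An{Y_j}\) and \(\An{D_j}\) are
\(O_F(\sqrt{y_j})\), and \(\An Y=O_F(\sqrt{y_J})\). With \(C_1=2C_0+2\),
the constants are now fixed as follows.
\begin{enumerate}
\item Take \(\log y_*\ge1000C_1\), with \(y_*\) so large that
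\(\An{\Lambda_j},\An{Y_j},\An{D_j}\le(y_j-1)/R\) for all \(j\).
\item Take \(\beta\le10^{-4}\) so small that \(\sum_j\beta_jn_j\le10^{-3}\)
and, for all \(j\),
\begin{equation}\label{eq:beta}
 \sum_{i\le j}e^{-n_i}\le\beta_j,\qquad
 e^{Rc_j}(eRc_j/n_j)^{n_j+1}\le e^{-n_j}.
\end{equation}
This is possible because \(\sum_j\beta_jn_j\ll\beta^{1/4}\) and
\(c_j/n_j\le\beta^{1/12}\).
\end{enumerate}
Lemma~\ref{lem:moments} and Proposition~\ref{prop:mollified} impose further
upper bounds on \(\beta\), in terms of constants that do not depend on it.
Since \(\An{e_n(f)}\le(1+\An f)^n\), these choices give
\begin{equation}\label{eq:norms}
 \An M,\ \An{M_{>j}},\ \An\Phi\le X^{1/1000},\qquad
 \An{b_j},\ \An{(Y-v)^2}\ll X^{2/1000}.
\end{equation}

The truncation errors are measured by
\[
 \rho_j=e^{R|\Lambda_j|}\frac{(R|\Lambda_j|)^{n_j+1}}{(n_j+1)!},\qquad
 \rho=\prod_{j\le J}(1+\rho_j)-1 .
\]
By \eqref{eq:beta},
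\begin{equation}\label{eq:cap}
 b_j\le1\quad\Longrightarrow\quad
 \rho_j\le e^{-n_j}\ \text{ and }\ |D_j|\le1/\beta_j .
\end{equation}
Write \(\omega(x)=(1+x^2)^{-1}\) and
\(\hat\phi(x)=\int\phi(\xi)e^{i\xi x}\,d\xi\), so that
\(\hat\phi\ll\omega\).

\begin{lemma}[Pointwise approximation]\label{lem:pointwise}
Both on \(\cB\) and in the model,
\[
 |e^{\Lambda_j}e_{n_j}(-\Lambda_j)-1|\le\rho_j,\qquad
 |e^\Lambda M-1|\le\rho,\qquad
 e^{-\lambda Y/2}\Phi=\hat\phi(Y-v)+O\bigl(\rho\,\omega(Y-v)\bigr).
\]
\end{lemma}

\begin{proof}
The identity \(e^{-z}e_n(z)-1=-\int_0^ze^{-u}u^n\,du/n!\) shows that
\(|e^{-z}e_{n_j}(z)-1|\le\rho_j\) whenever \(|z|\le R|\Lambda_j|\). This
gives the first two assertions. It also shows that the product in \(\Phi\)
equals \(e^{(\lambda/2+i\xi)Y}(1+\epsilon(\xi))\), where \(\epsilon\) is
entire and \(|\epsilon(\xi)|\le\rho\) on the disc \(|\xi|\le2\). By
Cauchy's estimate, \(\epsilon'\) and \(\epsilon''\) are \(O(\rho)\) on
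\([-1,1]\). The trivial bound and two integrations by parts give
\(\int\phi(\xi)\epsilon(\xi)e^{i\xi x}\,d\xi\ll\rho\,\omega(x)\) for real
\(x\). Take \(x=Y-v\).
\end{proof}

\section{Local estimates in the tilted model}\label{sec:model}

Define
\[
 Z=\E e^{\lambda Y},\qquad
 d\Pp_\lambda=Z^{-1}e^{\lambda Y}\,d\Pp,\qquad
 d\mu=\sqrt Q\,\omega(Y-v)\,d\Pp_\lambda .
\]
The variables \(U_\fp\) remain independent under \(\Pp_\lambda\), whose
mean we denote by \(\E_\lambda\). Let \(j_0\) be the largest index with
\(\beta_{j_0}\le(\log X)^{-1/2}\). Blocks with \(j\le j_0\) are called
\emph{early}, and the others \emph{late}.

\begin{lemma}[Local limit]\label{lem:local}
For large \(X\),
\[
 \log Z=\lambda^2Q/4+O_\beta(1),\qquad
 \Pp_\lambda\{|Y-v|\le1\}\ge Q^{-1/2}.
\]
Every \(f\ge0\) satisfies \(\int f\,d\mu\le\sqrt Q\,\E_\lambda f\). If
\(f\) depends only on the late blocks, then
\(\int f\,d\mu\ll\E_\lambda f\). In particular \(\mu\) has bounded mass.
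\end{lemma}

\begin{proof}
Let \(t_\fp\) be the summand of \(Y\) at \(\fp\), so
\(|t_\fp|\le4\N\fp^{-1/2}\). It vanishes when \(\fp\mid\ff_0\). Suppose
\(\fp\nmid\ff_0\) and \(\fp\notin S\). Since \(r\ge3\), we have
\(\E U_\fp=\E U_\fp^2=0\). Hence \(\E t_\fp\ll\N\fp^{-3/2}\) and
\(\E t_\fp^2=1/(2\N\fp)+O(\N\fp^{-3/2})\). Up to errors
\(O(\N\fp^{-3/2})\), the quantities \(\log\E e^{\lambda t_\fp}\),
\(\E_\lambda t_\fp\) and \(\Var_\lambda t_\fp\) are therefore
\(\lambda^2/(4\N\fp)\), \(\lambda/(2\N\fp)\) and \(1/(2\N\fp)\). Summing
with \eqref{eq:mertens} and \eqref{eq:B} gives the formula for \(Z\), and
\[
 \E_\lambda Y=v+O_\beta(1),\qquad
 \Var_\lambda Y=\frac Q2+O_\beta(1),\qquad
 \Var_\lambda Y_{\le j_0}=\frac Q4+O(1).
\]
The Berry--Esseen theorem \cite[\S XVI.5]{Feller} bounds the error in the
normal approximation to the distribution function of an independent sum by
\(O(\sigma^{-3}\sum\E_\lambda|t_\fp-\E_\lambda t_\fp|^3)\), where
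\(\sigma^2\) is the variance. The third moments have bounded sum, so for
both \(Y\) and \(Y_{\le j_0}\) the error is \(O(Q^{-3/2})\). It follows
that \(\sqrt Q\,\Pp_\lambda\{|Y-v|\le1\}\to2/\sqrt\pi>1\). It also follows
that \(Y_{\le j_0}\) lies in any unit interval with probability
\(O(Q^{-1/2})\). Thus \(\E_\lambda\omega(Y_{\le j_0}+x)\ll Q^{-1/2}\)
uniformly in \(x\), and conditioning on the late blocks proves the second
bound for \(\int f\,d\mu\). The first follows from \(\omega\le1\).
\end{proof}

\begin{lemma}[Localized moments]\label{lem:moments}
If \(\beta\) is small enough and \(X\) is large, then for \(1\le j\le J\)
\[
 \|\rho\|_{L^{16}(\mu)}\ll\beta,\qquad
 \|b_j\|_{L^2(\mu)}\le\beta_j^{m_j/4},\qquad
 \int e^{-8Y_{>j}}\,d\mu\ll\beta_j^{-O(1)}.
\]
\end{lemma}

\begin{proof}
Write \(\|\cdot\|_k\) for the norm of \(L^k(\Pp_\lambda)\), \(k\ge1\). Let
\(\Xi\) be \(\Lambda_j\) or a subsum of \(D_j\). Its summand at \(\fp\) is
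bounded by \(a_\fp=4\N\fp^{-1/2}\) in the first case, and by
\(a_\fp=2\N\fp^{-1/2}\log\N\fp/\log y_j\) in the second. That summand has
mean \(O(a_\fp\N\fp^{-1/2})\) under \(\Pp\). The same is true under
\(\Pp_\lambda\), since the tilt at \(\fp\) has density
\(1+O(\N\fp^{-1/2})\). Hoeffding's inequality~\cite{Hoeffding} for bounded
independent variables, applied to the real and imaginary parts, gives
\[
 \|\Xi\|_k\ll\sum a_\fp\N\fp^{-1/2}+\Bigl(k\sum a_\fp^2\Bigr)^{1/2}.
\]
Let \(D_j'\) be the early part of \(D_j\), for \(j>j_0\). By
\eqref{eq:mertens},
\begin{equation}\label{eq:subgaussian}
 \|\Lambda_j\|_k+\|D_j\|_k\ll\sqrt k,\qquad
 \|D_j'\|_k\ll\sqrt k\,\beta_{j_0}/\beta_j .
\end{equation}
In particular \(\E_\lambda e^{t|\Lambda_j|}\ll_t1\) for each fixed \(t\).

\emph{The truncation error.} By Cauchy--Schwarz and
\eqref{eq:subgaussian},
\(\|\rho_j\|_{16}\le(C/\sqrt{n_j})^{n_j+1}\le e^{-n_j}\) for small
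\(\beta\). Factor \(1+\rho=(1+\rho')(1+\rho'')\) into early and late
blocks. Expanding the products and using independence and \eqref{eq:beta},
we find \(\|\rho'\|_{16}\le2\beta_{j_0}\) and
\(\|\rho''\|_{16}\le2\beta\). Now \(\rho=\rho''+\rho'(1+\rho'')\), so
Lemma~\ref{lem:local} gives
\(\|\rho\|_{L^{16}(\mu)}\ll\beta+\sqrt Q\,\beta_{j_0}\ll\beta\).

\emph{The polynomials \(b_j\).} We claim that \(\Lambda_j\) and \(D_j\)
have norm \(O(\sqrt{m_j})\) in \(L^{4m_j}(\mu)\). If \(m_j\ge\log Q\), use
the first bound of Lemma~\ref{lem:local}, which loses only the bounded
factor \(Q^{1/(8m_j)}\). Otherwise \(\beta_j\gg1/\log Q\), so \(j>j_0\).
The second bound then applies to \(\Lambda_j\) and \(D_j-D_j'\). The first
suffices for \(D_j'\), since \(\sqrt Q\,\beta_{j_0}/\beta_j\to0\). The
claim follows, and for small \(\beta\)
\[
 \|b_j\|_{L^2(\mu)}\le2(Cm_j/c_j^2)^{m_j}
 \le2(C\beta_j^{1/3})^{m_j}\le\beta_j^{m_j/4}.
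\]

\emph{The exponential.} By independence,
\(\E_\lambda e^{-8Y_{>j}}\le e^{C(J-j)}\le\beta_j^{-C}\). For \(j\ge j_0\)
apply the second bound of Lemma~\ref{lem:local}. For \(j<j_0\) apply the
first, together with \(\sqrt Q\le1/\beta_j\).
\end{proof}

\section{Fixed-width windows in a two-prime family}\label{sec:windows}

Define measures on \(\cB\) and on the model by
\[
 d\nu=\sqrt Q\,Z^{-1}|\Phi|^2\,d\PB,\qquad
 d\nu^*=\sqrt Q\,Z^{-1}|\Phi|^2\,d\Pp .
\]
Lemma~\ref{lem:pointwise} gives
\begin{equation}\label{eq:domination}
 d\nu^*\ll(1+\rho)^2\,\omega(Y-v)\,d\mu .
\end{equation}
Let \(f\) depend on the primes of norm at most \(y=y_J\), with
\(\An f\ll X^{4/1000}\). Apply Theorem~\ref{thm:first} to \(f|\Phi|^2\).
By \eqref{eq:norms} and \(Z\gg_\beta1\), for large \(X\) we get
\begin{equation}\label{eq:transfer}
 \int f\,d\nu=\int f\,d\nu^*+O(X^{-1/100}),\qquad
 \int Lf\,d\nu=C_y\int e^\Lambda f\,d\nu^*+O(X^{-1/100}).
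\end{equation}

\begin{proposition}[Weighted mollified moments]\label{prop:mollified}
Put \(G=\sum_{j\le J}b_j/\beta_j\). If \(\beta\) is small enough and \(X\)
is large, then
\[
 \Bigl|\int LM\,d\nu\Bigr|\ge\frac18,\qquad
 \int\bigl(1+(Y-v)^2+G\bigr)\,d\nu\ll1,\qquad
 \int|LM|^2\,d\nu\ll_\beta1 .
\]
\end{proposition}

\begin{proof}
\emph{The first moment.} By Lemmas~\ref{lem:pointwise}
and~\ref{lem:moments},
\[
 \int e^\Lambda M\,d\nu^*-\sqrt Q\,\E_\lambda|\hat\phi(Y-v)|^2
 \ll\int\rho(1+\rho)^2\,d\mu\ll\beta .
\]
Make \(\beta\) so small that this difference has modulus at most \(1/16\).
For \(|x|\le1\) we have \(\Rea\hat\phi(x)\ge\cos1>1/2\), so
Lemma~\ref{lem:local} gives
\(\sqrt Q\,\E_\lambda|\hat\phi(Y-v)|^2\ge1/4\). Since \(C_y\to1\), the
first assertion follows from \eqref{eq:transfer}.

\emph{Localization.} By \eqref{eq:domination} and
Lemma~\ref{lem:moments},
\[
 \int(1+(Y-v)^2)\,d\nu^*\ll\int(1+\rho)^2\,d\mu\ll1,\qquad
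 \int b_j\,d\nu^*\ll\beta_j^{m_j/4}.
\]
We have \(\sum_j\beta_j^{m_j/4-1}\ll1\), because \(m_j\ge10\). The errors
from \eqref{eq:transfer} are negligible, because
\(\sum_j1/\beta_j\ll\log X\). This proves the second assertion.

\emph{The second moment.} The sums \(\Lambda_1\) and \(D_1\) are bounded
while \(c_1\to\infty\), so \(b_1\le1\) throughout \(\cB\). At a given point
of \(\cB\), let \(j\) be the largest index with \(b_1,\dots,b_j\le1\). By
\eqref{eq:cap}, \eqref{eq:beta} and Lemma~\ref{lem:pointwise}, we have
\(|M|\le2e^{-Y_{\le j}}|M_{>j}|\) there. Lemma~\ref{lem:upper} then gives
\(|LM|\le2e^{(C_0+1)/\beta_j}|M_{>j}|\). If \(j<J\), we also have
\(b_{j+1}>1\). Hence, at every point,
\[
 |LM|^2\le4e^{C_1/\beta}
 +4\sum_{j<J}e^{C_1/\beta_j}|M_{>j}|^2\,b_{j+1}.
\]
By \eqref{eq:norms}, we may apply \eqref{eq:transfer} to
\(|M_{>j}|^2b_{j+1}\). The choice of \(y_*\) gives
\(e^{C_1/\beta_j}=X^{C_1/\log y_j}\le X^{1/1000}\), so the errors have sum
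\(o(1)\). In the model, \(|M_{>j}|\le(1+\rho)e^{-Y_{>j}}\). H\"older's
inequality, \eqref{eq:domination} and Lemma~\ref{lem:moments} give
\[
 \int|M_{>j}|^2b_{j+1}\,d\nu^*
 \ll\|(1+\rho)^4\|_{L^4(\mu)}\,\|e^{-2Y_{>j}}\|_{L^4(\mu)}\,
 \|b_{j+1}\|_{L^2(\mu)}
 \ll\beta_j^{-O(1)}\beta_{j+1}^{m_{j+1}/4}.
\]
Since \(m_{j+1}\gg1/\beta_j\), multiplication by \(e^{C_1/\beta_j}\) leaves
a term of size at most
\[
 \exp\bigl(\beta_j^{-1}(C-c\log(1/\beta_j))\bigr)
\]
for some constants \(C,c>0\). The numbers \(1/\beta_j\) form a geometric
progression, so these terms have bounded sum.
\end{proof}

From now on \(\beta\) is fixed, and constants may depend on it.

\begin{proposition}[Window in a two-prime family]\label{prop:box}
There are \(h,c,X_0>0\), depending only on \(F,r,\kappa,B\), such that for
\(X\ge X_0\), every family satisfying \eqref{eq:sizes} and \eqref{eq:B},
and every \(|v|\le\kappa Q\),
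\[
 \PB\bigl\{\,\bigl|\log|L|-v\bigr|\le h\bigr\}\ge c\,Q^{-1/2}e^{-v^2/Q}.
\]
\end{proposition}

\begin{proof}
For \(H\ge1\), Proposition~\ref{prop:mollified} and Cauchy--Schwarz give
\[
 \frac18\le\frac{\nu(\cB)}H
 +\Bigl(\int|LM|^2\,d\nu\Bigr)^{1/2}\nu\{|LM|\ge1/H\}^{1/2}.
\]
So there is \(c_*>0\), independent of \(H\), with
\(\nu\{|LM|\ge1/H\}\ge2c_*\) for all large \(H\). By Markov's inequality we
can fix \(H\) so large that the event
\[
 \mathcal E=\{|LM|\ge1/H,\ |Y-v|\le H,\ G\le H\}
\]
has \(\nu(\mathcal E)\ge c_*\).

On \(\mathcal E\) we have \(b_j\le H\beta_j\) for every \(j\). If
\(\beta_j\le1/H\), then \(\rho_j\le e^{-n_j}\) by \eqref{eq:cap}. At most
\(1+\log H\) indices remain. For these, \(|\Lambda_j|\le Hc_j\le H^2\) and
\(\rho_j\le e^{2R|\Lambda_j|}\). Thus \(\rho\ll1\) on \(\mathcal E\), and
also \(|D_J|\le Hc_J\ll1\). Lemma~\ref{lem:pointwise} now gives
\(1/H\le|LM|\ll|L|e^{-Y}\), whence \(\log|L|\ge v-O(1)\).
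Lemma~\ref{lem:upper} at level \(J\) gives \(\log|L|\le v+O(1)\). This
determines \(h\).

Finally, \(|\Phi|^2\ll e^{\lambda v}\) on \(\mathcal E\), again by
Lemma~\ref{lem:pointwise}. With Lemma~\ref{lem:local} and
\(\lambda=2v/Q\), we conclude that
\[
 \PB(\mathcal E)\gg\frac{Ze^{-\lambda v}}{\sqrt Q}\,\nu(\mathcal E)
 \gg Q^{-1/2}e^{-v^2/Q}.\qedhere
\]
\end{proof}

\section{From two-prime families to all characters}\label{sec:all}

Let \(g(\fp)=\gcd(r,\N\fp-1)-1\). This is the number of nontrivial
characters of \((\cO_F/\fp)^\times\) of order dividing \(r\). Extend \(g\)
multiplicatively to squarefree ideals, and put
\[
 \Pi(x)=\prod_{\N\fp\le x}\Bigl(1+\frac{g(\fp)}{\N\fp}\Bigr).
\]

\begin{lemma}[Counting characters]\label{lem:count}
For large \(X\) we have \(|\cF(X)|\ll X\Pi(X)/\log X\). Moreover, there is
\(B=B(F,r)\) such that the characters \(\chi_0\) with \(\chi_0^r=1\),
\(q_0\le X^{1/20}\) and \eqref{eq:B} satisfy
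\(\sum_{\chi_0}1/q_0\gg\Pi(X)\).
\end{lemma}

\begin{proof}
\emph{The upper bound.} The restrictions of a Hecke character to the local
unit groups determine it up to a character of the narrow class group. If
\(\chi^r=1\), there are \(O(1)\) possible restrictions at each
\(\fp\mid r\). At any other prime there are \(g(\fp)\) nontrivial ones, all
of conductor \(\fp\). Hence \(|\cF(X)|\ll\sum g(\ff)\), summed over
squarefree \(\ff\) with \(\N\ff\le X\). For such an ideal,
\(\log X\le X/\N\ff+\sum_{\fp\mid\ff}\log\N\fp\). Therefore
\[
 \log X\sum_\ff g(\ff)
 \le X\Pi(X)+r\sum_\ff g(\ff)\sum_{\N\fp\le X/\N\ff}\log\N\fp
 \ll X\Pi(X).
\]

\emph{The lower bound.} Let \(z=X^\eta\), with a small constant \(\eta\).
For each \(\fp\notin S\) with \(\N\fp\le z\), choose independently a
character \(\theta_\fp\) of \((\cO_F/\fp)^\times\) of order dividing \(r\).
The probabilities are proportional to \(1\) for the trivial character and
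to \(1/\N\fp\) for each of the others. Put \(\theta=\prod\theta_\fp\), and
let \(\ff_0\) be the product of the primes with \(\theta_\fp\ne1\). Each
outcome has probability \(\asymp1/(\N\ff_0\,\Pi(z))\).

For \(u\in\cO_S^\times\), the sum of \(\theta_\fp(u)\) over the nontrivial
choices is \(g(\fp)\) or \(-1\). So \(\theta_\fp(u)\) has positive mean,
and so does \(\theta(u)\). Let \(n\) be the order of
\(\cO_S^\times/\cO_S^{\times r}\). Averaging over this group and keeping
only \(u=1\), we see that \(\theta\) is trivial on \(\cO_S^\times\) with
probability at least \(1/n\). In that case
\(\chi_0(\fa)=\theta(\alpha_\fa)\) is a Hecke character of conductor
\(\ff_0\) with \(\chi_0^r=1\), and distinct outcomes give distinct
characters.

The mean of \(\log\N\ff_0\) is \(O(\eta\log X)\), and that of
\(\sum_{\fp\mid\ff_0}1/\N\fp\) is \(O(1)\). Fix \(\eta\) small and \(B\)
large. By Markov's inequality, each of the conditions
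\(\N\ff_0\le X^{1/20}\) and \eqref{eq:B} then fails with probability at
most \(1/(4n)\). The outcomes satisfying all three conditions have total
probability at least \(1/(2n)\). Hence
\(\sum1/q_0\gg\Pi(z)\gg\Pi(X)\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:window}]
Take all the characters \(\chi_0\) of Lemma~\ref{lem:count}, and let
\(P_1\) run over the \(\gg\log X\) powers of two in \([X^{1/4},X^{1/3}]\).
Every character \(\chi=\chi_0\psi_1\psi_2\) in the resulting families lies
in \(\cF(X)\), because \(\chi^r=1\) and its restriction to the units at
\(\fp_1\) has order \(r\). The primes \(\fp_1,\fp_2\) are the only divisors
of \(\ff(\chi)\) of norm above \(X^{1/20}\), and \(\N\fp_1<\N\fp_2\). So
\(\chi\) arises from at most \([K:F]^2\) pairs \((\fP_1,\fP_2)\), and each
pair determines \(\chi_0\) and \(P_1\). Since
\(|\cB|\gg X/(q_0\log^2X)\), Lemma~\ref{lem:count} gives
\[
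 \sum_{\chi_0,P_1}|\cB|\gg\frac{X\Pi(X)}{\log X}\gg|\cF(X)| .
\]
Summing Proposition~\ref{prop:box} over these families proves
\eqref{eq:window}.
\end{proof}

The same count shows that \(|\cF(X)|\asymp X\Pi(X)/\log X\). For \(F=\QQ\)
we have \(\gcd(r,p-1)=\sum_{e\mid r,\ e\mid p-1}\varphi(e)\). Mertens'
theorem in progressions then gives \(\Pi(X)\asymp(\log X)^{d(r)-1}\), as
needed in Corollary~\ref{cor:Q}.

\begin{remark}\label{rem:thin}
Theorems~\ref{thm:main} and~\ref{thm:window} also hold within the subfamily
of \(\cF(X)\) in which the conductor is prime to \(r\) and every nontrivial
restriction to local units has order exactly \(r\). It suffices to let
\(g(\fp)\) count the characters of \((\cO_F/\fp)^\times\) of order exactly
\(r\), and to allow only these as nontrivial choices of \(\theta_\fp\).
Their sum at \(u\) is real and has modulus less than \(\N\fp\), so
\(\theta_\fp(u)\) still has positive mean. The rest of this section is
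unchanged.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:dist}]
Windows in \eqref{eq:window} whose centers are \(2h+1\) apart are disjoint.

(a) Take \(\kappa=1\), and sum over such a progression of windows inside
\((a\sqrt{Q/2},b\sqrt{Q/2})\). The right sides form a Riemann sum that
tends to \(2^{-1/2}c\,(2h+1)^{-1}\int_a^be^{-x^2/2}\,dx\).

(b) Apply Theorem~\ref{thm:window} with \(\kappa+1\) in place of
\(\kappa\), at the centers \(v=\pm(V+(n+1)(2h+1))\) with integers
\(0\le n\le Q/(V+\sqrt Q)\). Each sign gives at least \(Q/(V+\sqrt Q)\)
windows, and \(v^2/Q=V^2/Q+O_\kappa(1)\) at all of them.

(c) Take \(\kappa=|k|+1\), and use \(\gg\sqrt Q\) centers with
\(|v-kQ|\le\sqrt Q\). Each window contributes
\(\gg Q^{-1/2}e^{2kv-v^2/Q}\gg Q^{-1/2}e^{k^2Q}\) to the moment.
\end{proof}

\end{document}
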